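\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\disc}{\ov{\mathbb D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\rank}{rank}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[A Schwarz lemma for subgroups of $\bbC^n$]{A Schwarz lemma for finitely generated\\ subgroups of $\bbC^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\em Math Subject Classification 2020} 32A15, 32U15, 32E30, 11J81.}

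\begin{abstract}
We study the growth of holomorphic functions that vanish at the points of height at most $N$ of a finitely generated subgroup $\Gamma$ of $\bbC^n$. We prove a Schwarz lemma whose exponent is the Dirichlet exponent $\mu(\Gamma)$, which is the best possible. It holds whenever the generators are algebraic and, more generally, under a weak Diophantine condition. This answers a question of Waldschmidt. We reach the same exponent when the values of the function are only assumed to be small, and for this stronger statement we determine the critical exponent of an arbitrary $\Gamma$. Our main tool is a bound for the number of components of a sublevel set of a relative extremal function, which we combine with a theorem on the chords of a path.
\end{abstract}
\maketitle

\section{Introduction and statement of the results}

The classical Schwarz lemma, in the form used in transcendence theory, states that a holomorphic function of one variable with $k$ zeros in the disc of radius $r$ satisfies $|f|_r\le(2r/R)^k|f|_R$ for $R>r$. In several variables the zeros are never isolated, and their number must be replaced by a quantity that depends on their position. For a fixed finite set one can use the least degree of a hypersurface containing it, see \cite{Moreau}. However, the inequality then holds only when $r$ exceeds a radius that depends on the set in an uncontrolled way.

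Here we deal with the sets that occur in Schneider's method, namely large finite pieces of a finitely generated group, and with radii comparable to their diameter.

\medskip
We denote by $B_r$ the open Euclidean ball of radius $r$ about the origin of $\bbC^n$, and we set $|f|_r=\sup_{B_r}|f|$. Let $\gamma_1,\dots,\gamma_\ell\in\bbC^n$ be linearly independent over $\bbZ$ and span $\bbC^n$ over $\bbC$. Let $\Gamma$ be the group they generate and, for an integer $N\ge1$, put
$$
\Gamma_N=\big\{h_1\gamma_1+\dots+h_\ell\gamma_\ell:\ h_j\in\bbZ,\ |h_j|\le N\big\}.
$$
A dilation only affects the constants in our statements. We therefore assume throughout that $\sum_j|\gamma_j|\le\frac12$, so that
$$
S_N:=N^{-1}\Gamma_N\subseteq\ov B_{1/2}.
$$

\begin{defn}\label{def-SL}
Let $s>0$. In the following statements $c,C,N_0$ are positive constants, $N\ge N_0$, and $f$ is any function holomorphic near $\ov B_R$.

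We say that $\Gamma$ satisfies a {\em Schwarz lemma with exponent $s$} if, for suitable constants,
\begin{equation}\label{SL}
|f|_r\le\Big(\frac rR\Big)^{c\tau N^s}|f|_R,\qquad CN\le r\le R,
\end{equation}
whenever $f$ vanishes to order at least $\tau\ge1$ at each point of $\Gamma_N$.

We say that $\Gamma$ satisfies a {\em small value lemma with exponent $s$} if, for suitable constants and all integers $1\le D\le cN^s$,
\begin{equation}\label{SV}
|f|_r\le\Big(\frac{Cr}R\Big)^{D}|f|_R+\Big(\frac{Cr}N\Big)^{D}\max_{\Gamma_N}|f|,\qquad N\le r\le R.
\end{equation}
\end{defn}

The admissible exponents are bounded by the {\em Dirichlet exponent}
$$
\mu=\mu(\Gamma)=\min_{W}\frac{\ell-\rank(\Gamma\cap W)}{n-\dim W},
$$
where $W$ ranges over the complex subspaces different from $\bbC^n$. Indeed, let $\omega_\tau(\Gamma_N)$ be the least degree of a nonzero polynomial vanishing to order $\tau$ on $\Gamma_N$. If $W$ attains the minimum and has codimension $q$, then $\Gamma_N$ meets $O(N^{\mu q})$ cosets of $W$. Counting linear conditions on the polynomials on $\bbC^n/W$ gives
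\begin{equation}\label{upper}
\omega_\tau(\Gamma_N)\le C\tau N^\mu .
\end{equation}
Letting $R\to\infty$, we see that each of \eqref{SL} and \eqref{SV} forces $s\le\mu$.

The question whether the exponent $\mu$ can be reached, possibly up to $\eps$ and under an arithmetic assumption, goes back to Waldschmidt \cite[Ch.~7]{Wa79}. In his survey of open problems \cite[\S3]{Wa04} he lists a Schwarz lemma in several variables among the tools that transcendence theory lacks, and he singles out the sets $\Gamma_N$. We answer the question under the following assumption.

\begin{defn}\label{def-D}
The group $\Gamma$ is {\em Diophantine} if there is $A\ge1$ such that
\begin{equation}\label{Dio}
|v_1\wedge\dots\wedge v_k|\ge\exp\big(-AH^{1/n}\big)
\end{equation}
for all $H\ge1$, $1\le k\le n$, and all $v_1,\dots,v_k\in\Gamma_H$ linearly independent over $\bbC$. The left-hand side is the square root of the Gram determinant.
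\end{defn}

The coordinates of $v_1\wedge\dots\wedge v_k$ are linear forms in the minors of the matrix $(\gamma_1,\dots,\gamma_\ell)$, with integer coefficients of size $O(H^k)$. Hence, by Liouville's inequality, every $\Gamma\subseteq\ov\bbQ{}^{\,n}$ is Diophantine, even with a power of $H$ on the right of \eqref{Dio}. Our main result is the following.

\begin{thm}\label{main-1}
Every Diophantine group $\Gamma$, and in particular every group with algebraic generators, satisfies a Schwarz lemma and a small value lemma with exponent $\mu(\Gamma)$. The constants depend only on $n$, $\ell$ and $A$.
\end{thm}

By \eqref{upper}, the quantity $c\tau N^\mu$ in \eqref{SL} is optimal up to the value of $c$. The result can also be expressed in terms of areas. Let $\Theta_f(r)$ be the $(2n-2)$-dimensional volume of $\{f=0\}\cap B_r$, counted with multiplicity, divided by the volume of a ball of radius $r$ in $\bbC^{n-1}$.

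\begin{cor}\label{cor-area}
Let $\Gamma$ be Diophantine. There are $c,c',C>0$ such that, if $N$ is large, $r\ge CN$, and $f\not\equiv0$ is holomorphic in $B_r$ and vanishes to order at least $\tau$ on $\Gamma_N$, then
$$
\Theta_f(r)\ge c\tau N^\mu\ge c'\omega_\tau(\Gamma_N).
$$
\end{cor}

Our second theorem applies to every $\Gamma$. By a {\em polydisc} we always mean a set
$$
Q=\big\{z\in\bbC^n:\ |\la z,\xi_j\ra|<r_j,\ j=1,\dots,n\big\},
$$
where $\xi_1,\dots,\xi_n$ is an orthonormal basis and $0<r_j\le1$. We set
$$
r(Q)=\min_j r_j,\qquad \kappa(Q)=\prod_{j=1}^n\log\frac e{r_j},
$$
and we denote by $\cN(X,Q)$ the least number of translates of $Q$ that cover a set $X$. Consider the condition
\begin{itemize}
\item[$(\mathrm C_s)$] there is $c>0$ such that, for all large $N$, we have $\cN(S_N,Q)\ge c\,\kappa(Q)$ for every polydisc $Q$ with $r(Q)\ge\exp(-N^s)$.
\end{itemize}

\begin{thm}\label{main-2}
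If $\Gamma$ satisfies a small value lemma with exponent $s$, then $(\mathrm C_s)$ holds. Conversely, if $(\mathrm C_s)$ holds, then $\Gamma$ satisfies a Schwarz lemma and a small value lemma with every exponent $s'\in(0,s)$.
\end{thm}

Schwarz lemmas for well distributed sets originate with Bombieri and Lang \cite{BL}, who used Lelong's lower bound for the area of an analytic set. Their result was extended to small values by Masser \cite{Ma78} for polynomials and by Waldschmidt for holomorphic functions, and Moreau gave a real analogue; see \cite{Roy-pert} for this history. These results require the points to be evenly spread in a ball of $\bbC^n$ or of $\bbR^n$. Cartesian products are treated in \cite{Gramain}. The closest results to ours are those of Roy on perturbations of product sets \cite{Roy-pert} and on semi-cartesian products \cite{Roy-aux}. In the latter paper the exponent involves a condition on the distribution of the points, and examples show that some such condition is unavoidable. To our knowledge, no earlier result covers all finitely generated subgroups of $\ov\bbQ{}^{\,n}$, even with exponent $\mu-\eps$.

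For polynomials, the bound $\omega_1(\Gamma_N)\ge cN^\mu$ is Masser's zero estimate \cite{Ma81}, which Waldschmidt \cite{Wa81} used to bypass the Schwarz lemma in the case of exponential functions. Zero estimates rest on B\'ezout's theorem, which fails for holomorphic functions \cite{CS}. We count instead the components of a sublevel set, in the spirit of the coarse B\'ezout theorems of \cite{BPPSS}. When two points lie in the same component, we join them by a path and add up chords of this path to obtain a straight segment. This step is akin to the theorem of \cite{BJJ} on sums of continua, and to Nakamaye's way of producing a subgroup from sums of an exceptional curve \cite{Nakamaye}.

Here is the plan of the paper. Section \ref{sec-prel} lists the known results that we need. In Section \ref{sec-dom} we reduce both inequalities to a statement about plurisubharmonic functions. Section \ref{sec-comp} contains the bound for the number of components. We prove Theorem \ref{main-1} and Corollary \ref{cor-area} in Section \ref{sec-main}, and Theorem \ref{main-2} in Section \ref{sec-gen}. A few open problems are collected in Section \ref{sec-final}.

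\section{Preliminaries and known facts}\label{sec-prel}

We write $\disc$ for the closed unit disc of $\bbC$, and $Fv=\{\zeta v:\zeta\in F\}$ for $F\subseteq\bbC$ and $v\in\bbC^n$. For $X\subseteq\bbC^n$ we denote by $X(m)$ the sum $X+\dots+X$ of $m$ copies of $X$. If $w_1,\dots,w_p$ is a basis of a subspace $W$ and $|w_i|\le1$, then Cramer's rule gives
\begin{equation}\label{cramer}
W\cap B_r\subseteq\disc w_1+\dots+\disc w_p,\qquad r=|w_1\wedge\dots\wedge w_p|.
\end{equation}

\subsection{Plurisubharmonic functions}
We abbreviate plurisubharmonic to psh, and we allow the constant $-\infty$. The operator $dd^c$ is normalized so that $dd^c\log|\zeta|$ is the Dirac mass in $\bbC$. For bounded psh $u$, the measure $(dd^cu)^n$ is that of Bedford and Taylor \cite{BT}. The first three facts below can be found in \cite{Demailly,Klimek}, and the fourth is a special case of \cite{Blocki}.
\begin{itemize}
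\item[(P1)] If $u$ is psh, then $\sup_{B_r}u$ is a convex function of $\log r$. In particular, if $u\le0$ on $x+B_R$ and $u$ has Lelong number at least $\tau$ at $x$, then $u(z)\le\tau\log(|z-x|/R)$ on $x+B_R$. Also, a polynomial of degree at most $D$ satisfies $|P|_R\le(R/r)^D|P|_r$ for $r\le R$.
\item[(P2)] Let $U\subseteq\Omega$ be open sets, $u$ psh on $\Omega$ and $v$ psh on $U$, with $\limsup_{z\to x}v(z)\le u(x)$ for all $x\in\Omega\cap\partial U$. Then the function equal to $\max(u,v)$ on $U$ and to $u$ elsewhere is psh on $\Omega$.
\item[(P3)] (Chern--Levine--Nirenberg.) If $u$ is psh on $B_{n+2}$ and $-1\le u\le0$, then $\int_{B_{n+1}}(dd^cu)^n\le C_n$.
\item[(P4)] Let $b,\lambda_1,\dots,\lambda_n>0$ and $g(z)=\max\{-1,\ \max_j\lambda_j^{-1}\log(|z_j|/b)\}$. Then $(dd^cg)^n$ has total mass $(\lambda_1\cdots\lambda_n)^{-1}$ and is carried by the torus $\{|z_j|=be^{-\lambda_j},\ j=1,\dots,n\}$.
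\end{itemize}

\subsection{Chords of a path}
A theorem of Stromquist and Woodall \cite{SW} states the following. Given $k$ non-atomic probability measures on $[0,1]$ and $\alpha\in[0,1]$, there is a union of at most $k$ intervals that has measure $\alpha$ for each of them.

\begin{lem}\label{chords}
Let $U\subseteq\bbC^n$ be open and connected, $x,y\in U$ and $0\le\alpha\le1$. Then $\alpha(x-y)$ is a sum of $2n+1$ elements of $U-U$.
\end{lem}

\begin{proof}
Let $\varphi:[0,1]\to U$ be a piecewise affine path from $y$ to $x$, with real coordinates $\varphi_1,\dots,\varphi_{2n}$, and let $K>\sup|\varphi'|$. Apply the theorem above to the normalizations of the $2n+1$ positive measures $d\sigma$ and $(\varphi_i'(\sigma)+K)\,d\sigma$. We obtain a disjoint union $I$ of at most $2n+1$ intervals such that $\int_I\varphi'\,d\sigma=\alpha(x-y)$. The integral of $\varphi'$ over an interval belongs to $U-U$, and so does $0$.
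\end{proof}

\subsection{Lattice points}
Let $\Lambda$ be a lattice of rank $k\ge1$ in a normed real vector space, with successive minima $\lambda_1\le\dots\le\lambda_k$. Then, see \cite{Henk},
\begin{equation}\label{henk}
\#\{h\in\Lambda:\ \|h\|\le T\}\le2^k\prod_{i=1}^k\Big(1+\frac{2T}{\lambda_i}\Big).
\end{equation}

\section{Domination by iterated sums}\label{sec-dom}

In this section we introduce the notion on which our proofs are based, and we show how it leads to \eqref{SL} and \eqref{SV}. We set
$$
a=n+2,\qquad\Omega_m=B_{am}.
$$
The letters $Y,Y'$ always denote open subsets of $\Omega_1$ that contain the origin.

\begin{defn}
Let $m\ge1$ be an integer and $0<\theta\le1$. A set $Z\subseteq\Omega_m$ is {\em $(m,\theta)$-dominated} by $Y$ if every psh function $u\le0$ on $\Omega_m$ with $u\le-1$ on $Y(m)$ satisfies $u\le-\theta$ on $Z$.
\end{defn}

The set $Y$ is $(1,1)$-dominated by itself. Domination persists if we shrink $Z$, enlarge $Y$, increase $m$ or decrease $\theta$.

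\begin{lem}\label{sums}
The following properties hold.
\begin{itemize}
\item[(i)] If $Z_i$ is $(m_i,\theta_i)$-dominated by $Y$ for $i=1,2$, then $Z_1+Z_2$ is $(m_1+m_2,\theta_1\theta_2)$-dominated by $Y$.
\item[(ii)] If $Y'$ is $(m,\theta)$-dominated by $Y$ and $Z$ is $(m',\theta')$-dominated by $Y'$, then $Z$ is $(mm',\theta^{m'}\theta')$-dominated by $Y$.
\end{itemize}
\end{lem}

\begin{proof}
Let $u\le0$ be psh on $\Omega_{m_1+m_2}$, with $u\le-1$ on $Y(m_1+m_2)$. For fixed $w\in Y(m_2)$ we apply the definition to $z\mapsto u(z+w)$, and we find that $u\le-\theta_1$ on $Z_1+Y(m_2)$. For fixed $z\in Z_1$ we then apply it to $w\mapsto u(z+w)/\theta_1$. This proves (i).

By (i), the set $Y'(m')$ is $(mm',\theta^{m'})$-dominated by $Y$. Hence, if $u\le0$ is psh on $\Omega_{mm'}$ and $u\le-1$ on $Y(mm')$, then $u/\theta^{m'}\le-1$ on $Y'(m')$, and (ii) follows.
\end{proof}

We write $Z\prec Y$ if $Z$ is $(m,\theta)$-dominated by $Y$ with $m$ and $\theta$ depending only on parameters that have been declared fixed. By Lemma \ref{sums}, this relation is preserved by a bounded number of sums and compositions.

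\begin{lem}\label{discs}
Let $K\ge1$ and $|v|\le1$. Let $F\subseteq\bbC$ be either the segment $[-1,1]$ or the set
\begin{equation}\label{grid}
F_{J,\delta}=\bigcup_{h=-J}^{J}\Big(\frac hJ+\delta\,\disc\Big),\qquad\text{where $J\ge1$ is an integer and }e^{-KJ}\le\delta\le1 .
\end{equation}
If $Fv$ is $(m,\theta)$-dominated by $Y$, then $\disc v$ is $(m,c_K\theta)$-dominated by $Y$, where $c_K>0$ depends only on $K$.
\end{lem}

\begin{proof}
We claim that $F$ carries a probability measure $\nu$ such that
$$
\int\log|\zeta-\eta|\,d\nu(\eta)\ge-K-2\qquad\text{for all }\zeta\in\bbC.
$$
For the segment we take normalized length, and the integral is at least $-1$. For $F_{J,\delta}$ we take the average of the normalized lengths on the $2J+1$ circles. The integral is then the average of the numbers $\log\max(|\zeta-h/J|,\delta)$. If we order the points $h/J$ by their distance from $\zeta$ and label them $0,\dots,2J$, the $i$-th one is at distance at least $i/(2J)$. So the sum of these numbers is at least
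$$
\log\delta+\log\frac{(2J)!}{(2J)^{2J}}\ge-KJ-2J,
$$
and the claim follows.

Note that $F\subseteq2\disc$, and consider on $\{|\zeta|<3\}$ the Green potential
$$
G(\zeta)=\int\log\Big|\frac{3(\zeta-\eta)}{9-\ov\eta\zeta}\Big|\,d\nu(\eta).
$$
It is harmonic off $F$ and tends to $0$ at the boundary. Moreover, $G\ge-K'$ with $K'=K+2+\log5$, and $G\le\log\frac9{11}$ on $\disc$. Let $u\le0$ be psh on $\Omega_m$ with $u\le-1$ on $Y(m)$. The function $\zeta\mapsto u(\zeta v)$ is subharmonic and nonpositive for $|\zeta|<3$, and it is at most $-\theta$ on $F$. By the maximum principle it is bounded above by $\theta G/K'$, which gives the conclusion.
\end{proof}

\begin{prop}\label{reduction}
Suppose that there are $m,\theta,\eps,s$ such that, for all large $N$, the ball $B_1$ is $(m,\theta)$-dominated by $S_N+B_{\exp(-\eps N^s)}$. Then $\Gamma$ satisfies a Schwarz lemma and a small value lemma with exponent $s$. Moreover, there is $c>0$ such that, for large $M$,
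\begin{equation}\label{SLpsh}
\sup_{B_r}u\le\sup_{B_R}u-c\tau M^s\log\frac Rr,\qquad aM\le r\le R,
\end{equation}
whenever $u$ is psh near $\ov B_R$ and has Lelong number at least $\tau>0$ at each point of $\Gamma_M$.
\end{prop}

\begin{proof}
Given a large $M$, let $N=\lfloor M/m\rfloor$, so that $M/2\le mN\le M$. For $0<t\le\eps N^s$ put $\rho=e^{-t}$ and $Y=S_N+B_\rho$. Then $B_1$ is $(m,\theta)$-dominated by $Y$, and $Y(m)$ is the union of the balls $x+B_{m\rho}$ with $x\in N^{-1}\Gamma_{mN}$. For each such $x$ we have $x+B_m\subseteq\Omega_m$.

To prove \eqref{SLpsh}, take $t=\eps N^s$ and $u\not\equiv-\infty$. By (P1), the function
$$
z\mapsto\frac1{\tau t}\Big(u(Nz)-\sup_{B_{amN}}u\Big)
$$
is at most $-1$ on $Y(m)$, and it is nonpositive on $\Omega_m$. Hence $\sup_{B_N}u\le\sup_{B_{amN}}u-\theta\tau t$. By convexity, the slope of $\sup_{B_r}u$ as a function of $\log r$ is at least $\theta\tau t/\log(am)$ for $r\ge amN$. This is \eqref{SLpsh}, and the choice $u=\log|f|$ gives the Schwarz lemma.

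Next, let $K=3\log(am)/\theta$, let $1\le D\le\eps N^s/K$, and take $t=KD\ge3$. We claim that
\begin{equation}\label{norming}
|P|_M\le e^{KD}\max_{\Gamma_M}|P|\qquad\text{if }\deg P\le D.
\end{equation}
Put $p(z)=P(Nz)$ and normalize it by $|p|_{am}=1$. Since $amN\ge M$, we have $|P|_M\le1$. Suppose that $\max_{\Gamma_M}|P|\le\rho$. By the one-variable Schwarz lemma on lines, $|p(z)-p(x)|\le2\rho$ on each ball $x+B_{m\rho}$ above. Thus $|p|\le3\rho\le e^{-t/2}$ on $Y(m)$, and domination gives $|p|_1\le e^{-\theta t/2}$. On the other hand, $|p|_1\ge(am)^{-D}=e^{-\theta t/3}$ by (P1). This contradiction proves \eqref{norming}.

Finally, let $f$ be holomorphic near $\ov B_R$ and $M\le r\le R$. We may assume that $R\ge2r$, since otherwise \eqref{SV} is trivial. Let $P$ be the sum of the terms of degree less than $D$ in the Taylor series of $f$. Cauchy's inequalities on lines through the origin give $|f-P|_\sigma\le2(\sigma/R)^D|f|_R$ for $\sigma\le R/2$. Therefore, by (P1) and \eqref{norming},
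$$
|f|_r\le2\Big(\frac rR\Big)^D|f|_R+\Big(\frac{e^Kr}M\Big)^D\Big(\max_{\Gamma_M}|f|+2\Big(\frac MR\Big)^D|f|_R\Big),
$$
which is the small value lemma.
\end{proof}

\section{The components of a sublevel set}\label{sec-comp}

We now come to the key estimate, which does not involve the group $\Gamma$. In this section only $n$ is fixed, and $S\subseteq\ov B_{1/2}$ is a finite set with $0\in S=-S$.

\begin{prop}\label{partition}
For every polydisc $Q$, the set $S$ can be partitioned into at most $C_n\kappa(Q)$ classes in such a way that
$$
\disc(x-y)\prec S+Q
$$
whenever $x$ and $y$ belong to the same class.
\end{prop}

\begin{proof}
Let $Y=S+Q\subseteq B_{n+1}$, and consider the relative extremal function
$$
\psi(z)=\sup\big\{u(z):\ u\text{ psh on }\Omega_1,\ u\le0,\ u\le-1\text{ on }Y\big\}.
$$
Since $Y$ is open, the upper semicontinuous regularization of $\psi$ is one of the competitors. Hence $\psi$ is psh, $-1\le\psi\le0$, and $\psi=-1$ on $Y$. The set $U=\{\psi<-\frac12\}$ is open and symmetric, it contains $Y$, and it is $(1,\frac12)$-dominated by $Y$. Let $U_1,\dots,U_M$ be the connected components of $U$ that meet $S$. The classes are the sets $S\cap U_i$.

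Let $x,y$ belong to the same class. By Lemma \ref{chords} and the symmetry of $U$, the segment $[-1,1](x-y)$ is contained in $U(4n+2)$. By Lemma \ref{sums} we have $U(4n+2)\prec Y$. Since $|x-y|\le1$, Lemma \ref{discs} gives $\disc(x-y)\prec Y$.

It remains to bound $M$. Choose $x_i\in S\cap U_i$. The set $x_i+Q$ is connected and lies in $Y$, so it is contained in $U_i$. Let $\xi_j$ and $r_j$ be the axes and the radii of $Q$. Put $\lambda_j=\log\big(2(n+3)/r_j\big)$ and
$$
g_i(z)=\max\Big\{-1,\ \max_j\frac1{\lambda_j}\log\frac{|\la z-x_i,\xi_j\ra|}{n+3}\Big\}.
$$
Then $-1\le g_i<0$ on $\Omega_1$. By (P4), the measure $(dd^cg_i)^n$ has mass
$$
(\lambda_1\cdots\lambda_n)^{-1}\ge c_n/\kappa(Q),
$$
and it is carried by the torus $\{|\la z-x_i,\xi_j\ra|=r_j/2,\ j=1,\dots,n\}$, which lies in $x_i+Q$. Define
$$
\Psi=\max\Big(\psi,\frac{g_i-2}4\Big)\ \text{ on }U_i,\qquad\Psi=\psi\ \text{ on }\Omega_1\setminus\bigcup_iU_i.
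$$
We have $-\frac34\le(g_i-2)/4<-\frac12$ on $\Omega_1$, while $\psi\ge-\frac12$ on $\Omega_1\cap\partial U_i$. By (P2), the function $\Psi$ is psh, and $-1\le\Psi\le0$. On the open set $x_i+Q$ we have $\psi=-1$, and hence $\Psi=(g_i-2)/4$. These sets are disjoint and contained in $B_{n+1}$, so (P3) yields
$$
\frac{4^{-n}c_nM}{\kappa(Q)}\le\int_{B_{n+1}}(dd^c\Psi)^n\le C_n.\qedhere
$$
\end{proof}

The following consequence will be used in Section \ref{sec-gen}.

\begin{cor}\label{step}
Let $Q$ be a polydisc with $r(Q)\ge\rho>0$. There is a polydisc $Q'$ with $r(Q')\ge\rho$ such that
$$
\cN(S,Q')\le C_n\kappa(Q)\qquad\text{and}\qquad S+Q'\prec S+Q.
$$
\end{cor}

\begin{proof}
Let $V$ be the compact set consisting of $\ov B_\rho$ and of the differences $x-y$ of points in the same class of Proposition \ref{partition}. Then $V\subseteq\ov B_1$. Moreover, $\disc v\prec S+Q$ for all $v\in V$; for $v\in\ov B_\rho$ this holds because $\ov B_\rho\subseteq Q+Q$.

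Choose successively $v_j\in V$ at maximal distance $r_j'$ from the span of $v_1,\dots,v_{j-1}$, so that $\rho\le r_j'\le1$. Let $\xi_1',\dots,\xi_n'$ be the Gram--Schmidt basis obtained from $v_1,\dots,v_n$, and let $Q'$ be the polydisc with these axes and radii. By maximality, $V\subseteq\ov{Q'}$. Each class therefore lies in a translate of $\ov{Q'}$, which is covered by $4^n$ translates of $Q'$. This proves the first assertion.

Let $z=\sum_ic_iv_i\in Q'$. From $\la z,\xi'_j\ra=c_jr_j'+\sum_{i>j}c_i\la v_i,\xi'_j\ra$ we get $|c_j|\le1+\sum_{i>j}|c_i|$, and hence $|c_j|\le2^{n-j}$. Thus $Q'$ is contained in a sum of $2^n-1$ discs $\disc v_j$, and the second assertion follows from Lemma \ref{sums}.
\end{proof}

\section{The Schwarz lemma for Diophantine groups}\label{sec-main}

Before proving Theorem \ref{main-1} we establish two lemmas on the subspaces $W\subseteq\bbC^n$ spanned by elements of $\Gamma$. For such a $W$, let $H(W)$ be the least integer $H\ge1$ such that $\Gamma_H\cap W$ spans $W$. In particular, $H(\{0\})=H(\bbC^n)=1$. The first lemma shows that a subspace with large $H(W)$ has many cosets.

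\begin{lem}\label{cosets}
Let $W$ have codimension $q\ge1$ and be spanned by elements of $\Gamma_{2N}$. Then $\Gamma_N$ meets at least $c_\ell H(W)N^{\mu q}$ cosets of $W$, where $c_\ell>0$ depends only on $\ell$.
\end{lem}

\begin{proof}
The case $W=\{0\}$ is clear, since $\ell\ge\mu n$. Otherwise, let
$$
\Lambda=\Big\{h\in\bbZ^\ell:\ \sum_jh_j\gamma_j\in W\Big\}.
$$
Its rank $k$ satisfies $1\le k\le\ell-\mu q$. Its successive minima with respect to the maximum norm are positive integers. The images in $\Gamma$ of any $k$ independent vectors of $\Lambda$ span $W$, so that $\lambda_k\ge H(W)$. Since $H(W)\le2N$, inequality \eqref{henk} shows that $\Lambda$ has at most $C_\ell N^k/H(W)$ points of norm at most $2N$. Each coset of $W$ contains at most this many of the $(2N+1)^\ell$ points of $\Gamma_N$, and the lemma follows.
\end{proof}

The second lemma shows that a dominated ball in $W$ can be enlarged when $H(W)$ is small. In the rest of this section $\Gamma$ is Diophantine, and the fixed parameters for $\prec$ are $n$ and $A$. We set $K_1=1+2n^2+2A$.

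\begin{lem}\label{ball}
Suppose that $S_N\subseteq Y$. Let $v_1,\dots,v_p\in\Gamma_{2N}$, with $p\ge1$, be a basis of a subspace $W$, and assume that $\disc(v_i/N)\prec Y$ for all $i$. Then $W\cap B_r\prec Y$ for some $r\in(0,1]$ such that
$$
\Big(\log\frac er\Big)^{p}\le K_1^n\,H(W)\quad\text{if }p<n,\qquad\log\frac er\le K_1\quad\text{if }p=n.
$$
\end{lem}

\begin{proof}
Let $K=n^2+2A$ and $\delta=\exp(-KN^{1/n})$. By \eqref{Dio},
$$
N^{-p}|v_1\wedge\dots\wedge v_p|\ge N^{-n}\exp\big(-A(2N)^{1/n}\big)\ge\delta.
$$
Hence $W\cap B_\delta\prec Y$, by \eqref{cramer} and Lemma \ref{sums}. Write $H=H(W)$.

If $H>N^{1-1/n}$, then $p<n$. In this case we take $r=\delta$, and we have
$$
\big(\log(e/r)\big)^{p}\le K_1^{n}N^{(n-1)/n}\le K_1^nH.
$$

Suppose now that $H\le N^{1-1/n}$, and let $J=\lfloor N/H\rfloor\ge N^{1/n}/2$. Choose a basis $v_1',\dots,v_p'$ of $W$ in $\Gamma_H$ and put $w_i=Jv_i'/N$, so that $|w_i|\le\frac12$. For integers $|h|\le J$ we have $(h/J)w_i=hv_i'/N\in S_N$. With the notation of \eqref{grid}, this gives
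$$
F_{J,\delta}\,w_i\subseteq S_N+(W\cap B_\delta)\prec Y.
$$
Since $\delta\ge e^{-2KJ}$, Lemma \ref{discs} shows that $\disc w_i\prec Y$. Using \eqref{cramer} again, we obtain $W\cap B_r\prec Y$ with
$$
r=|w_1\wedge\dots\wedge w_p|\ge(2H)^{-n}\exp\big(-AH^{1/n}\big).
$$
Thus $\log(e/r)\le K_1H^{1/n}$, which implies both assertions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-1}]
Let $\eps\in(0,\frac12]$ be a constant to be chosen below. Take $N$ so large that $t=\eps N^\mu\ge1$, and set
$$
\rho=e^{-t},\qquad S=S_N,\qquad Y=S+B_\rho.
$$
We construct by induction $\bbC$-linearly independent vectors $v_1,\dots,v_n\in\Gamma_{2N}$ such that $\disc(v_i/N)\prec Y$.

Suppose that $v_1,\dots,v_p$ have been found, with $0\le p<n$. Let $W$ be their span, $q=n-p$ and $H=H(W)$. If $p\ge1$, let $r$ be given by Lemma \ref{ball}. Let $Q$ be a polydisc with $p$ axes in $W$, of radius $r$, and $q$ axes in $W^\perp$, of radius $\rho$. It is the sum of $n$ discs, each contained in $W\cap B_r$ or in $B_\rho$. Hence $S+Q\prec Y$. Moreover,
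$$
\kappa(Q)\le K_1^nH(1+t)^q\le2\eps K_1^n\,HN^{\mu q}.
$$
By Proposition \ref{partition}, the set $S$ splits into at most $2\eps C_nK_1^nHN^{\mu q}$ classes. By Lemma \ref{cosets}, it meets at least $c_\ell HN^{\mu q}$ cosets of $W$. We now fix $\eps$, depending only on $n,\ell,A$, so that $2\eps C_nK_1^n<c_\ell$. Then some class contains two points $x,y$ with $x-y\notin W$. The vector $v_{p+1}=N(x-y)$ belongs to $\Gamma_{2N}\setminus W$, and
$$
\disc(v_{p+1}/N)\prec S+Q\prec Y.
$$
This completes the induction. As there are only $n$ steps, the domination constants depend only on $n$ and $A$.

Finally, we apply Lemma \ref{ball} with $p=n$ and obtain $B_r\prec Y$ with $r\ge e^{1-K_1}$. The ball $B_1$ lies in the sum of $\lceil1/r\rceil$ copies of $B_r$, so that $B_1\prec Y$. The theorem follows from Proposition \ref{reduction} with $s=\mu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-area}]
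We first recall a standard estimate for potentials. Consider the Fr\'echet space of real functions $v\in L^1_{\rm loc}(B_8)$ such that $dd^cv$ has order zero. By the $dd^c$-lemma on a ball, $dd^c$ maps it onto the Fr\'echet space of closed real $(1,1)$-currents of order zero. This map is therefore open. Since the mass of a positive current is controlled by its trace, every psh function $u\not\equiv-\infty$ on $B_8$ differs by a pluriharmonic function from a psh function $v$ with
$$
\int_{B_4}|v|\le C_n\,\Delta u(B_8).
$$

Let $r\ge8aN$ and apply this to $u(z)=\log|f(aNz)|$. By the Poincar\'e--Lelong formula, $\Delta u(B_8)$ is a constant multiple of $\Theta_f(8aN)$. The function $v$ has the same Lelong numbers as $u$, so \eqref{SLpsh}, which holds with $s=\mu$, gives
$$
c\tau N^\mu\log2\le\sup_{B_2}v-\sup_{B_1}v\le C_n\int_{B_4}|v|\le C_n'\,\Theta_f(8aN).
$$
In the second inequality we used the sub-mean value property. Since $\Theta_f$ is nondecreasing, the first bound of the corollary follows. The second one is \eqref{upper}.
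\end{proof}

\section{The small value lemma for arbitrary groups}\label{sec-gen}

This section is devoted to Theorem \ref{main-2}. Constants may now depend on the generators of $\Gamma$ and on the exponents, but not on $N$.

\begin{proof}[Proof of Theorem \ref{main-2}]
We begin with the necessity of $(\mathrm C_s)$. Assume \eqref{SV} and let $D=\lfloor cN^s\rfloor$. Taking $r=N$ and letting $R\to\infty$, we find that
\begin{equation}\label{low}
\max_{S_N}|P|\ge C^{-D}|P|_1\qquad\text{if }\deg P<D.
\end{equation}
Let $Q$ be a polydisc with axes $\xi_j$, radii $r_j$ and $r(Q)\ge\exp(-N^s)$, and put $L_j=\log(e/r_j)$. We fix a constant $K$ such that $1+N^s\le KD$ for all large $N$, and such that $(4n+1)e^{n-K}<1/C$. In particular, $L_j\le KD$.

Cover $S_N$ by $M=\cN(S_N,Q)$ sets $x_i+Q$. Each of them meets $S_N$, so that $|x_i|\le n+1$. For a polynomial $P$ of degree less than $D$, write
$$
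P\Big(x_i+\sum_jw_j\xi_j\Big)=\sum_\alpha c_{i,\alpha}w^\alpha.
$$
The number of multiindices with $\sum_j\alpha_jL_j\le KD$ is at most
$$
\prod_j\Big(1+\frac{KD}{L_j}\Big)\le\frac{(2KD)^n}{\kappa(Q)}.
$$
The space of these polynomials has dimension at least $D^n/n!$. Hence, if $M<\kappa(Q)/(n!(2K)^n)$, there is such a $P$ with $|P|_1=1$ and with $c_{i,\alpha}=0$ for all $i$ and all these multiindices. By (P1) and Cauchy's inequalities on $\{|w_j|\le e\}$, we have $|c_{i,\alpha}|\le(4n+1)^De^{-|\alpha|}$. Each nonzero term is therefore at most $(4n+1)^De^{-KD}$ on $x_i+Q$, and there are at most $D^n\le e^{nD}$ terms. Thus $\max_{S_N}|P|<C^{-D}$, contrary to \eqref{low}. This proves $(\mathrm C_s)$.

\smallskip
Conversely, assume $(\mathrm C_s)$ and let $0<s'<s$. Fix $\eta\in(0,1)$ with $(1-\eta)s>s'$, and an integer $k>ns'/\eta$. Put
$$
t=N^{s'},\qquad\rho=e^{-t},\qquad Y=S_N+B_\rho.
$$
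Let $Q_0$ be a polydisc with all radii equal to $\rho$, so that $S_N+Q_0\prec Y$. Applying Corollary \ref{step} $k$ times, we get polydiscs $Q_1,\dots,Q_k$ with
$$
r(Q_j)\ge\rho,\qquad\cN(S_N,Q_j)\le C_n\kappa(Q_{j-1}),\qquad S_N+Q_j\prec Y.
$$
Since $1\le\kappa(Q_j)\le(1+t)^n$, there is $j\ge1$ such that $\kappa(Q_{j-1})\le(1+t)^{n/k}\kappa(Q_j)$. For $Q=Q_j$ we then have
\begin{equation}\label{few}
\cN(S_N,Q)\le CN^{ns'/k}\kappa(Q).
\end{equation}

We claim that $r(Q)\ge e^{-N}$ when $N$ is large. Suppose instead that $Q$ has an axis $\xi$ of radius less than $e^{-N}$. Since the generators span $\bbC^n$, one of them, say $\gamma$, satisfies $|\la\gamma,\xi\ra|\ge c_0$, where $c_0>0$ does not depend on $\xi$. Let $N'=\lceil N^{1-\eta}\rceil$ and $d=\lceil2N'/c_0\rceil$. The sets
$$
\Gamma_{N'}+hd\gamma,\qquad h\in\bbZ,\quad0\le h\le(N-N')/d,
$$
are contained in $\Gamma_N$, and there are at least $cN^\eta$ of them. Their images under $\la\cdot,\xi\ra$ are at mutual distance at least $N'$, so a translate of $NQ$ meets at most one of them. Therefore
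$$
\cN(S_N,Q)\ge cN^\eta\,\cN(\Gamma_{N'},NQ).
$$
Let $Q'$ have the same axes as $Q$ and radii $\min(1,r_iN/N')$, where the $r_i$ are the radii of $Q$. The intersection of $B_{N'}$ with a translate of $NQ$ lies in a translate of $N'Q'$. Moreover, $r(Q')\ge\rho\ge\exp(-(N')^s)$ and $\kappa(Q)\le(1+\log N)^n\kappa(Q')$. By $(\mathrm C_s)$,
$$
\cN(\Gamma_{N'},NQ)\ge\cN(S_{N'},Q')\ge c\,\kappa(Q')\ge c\,(1+\log N)^{-n}\kappa(Q).
$$
Since $\eta>ns'/k$, the last two displays contradict \eqref{few} for large $N$. This proves the claim.

By the claim, $F_{N,\delta}\,\gamma_i\subseteq S_N+Q\prec Y$ for $\delta=e^{-N}$ and every generator $\gamma_i$. Lemma \ref{discs} gives $\disc\gamma_i\prec Y$. Since the generators span $\bbC^n$, the ball $B_1$ lies in a sum of boundedly many of these discs. Hence $B_1\prec Y$, and Proposition \ref{reduction} completes the proof.
\end{proof}

\section{Final remarks and open problems}\label{sec-final}

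Some arithmetic assumption is needed in Theorem \ref{main-1}, and for the small value lemma this is visible already when $n=1$. Let $\Gamma$ be a dilate of $\bbZ+\alpha\bbZ$, so that $\mu=2$. Here $\alpha$ is a real irrational number such that, for every $j$, the inequality $|q\alpha-p|\le\exp(-q^j)$ has solutions in integers with $q$ arbitrarily large. Given $s>1$, choose integers $k>1/(s-1)$ and $j>ks$, and take $N=q^k$. Then $S_N$ is covered by $O(N^{1+1/k})$ discs of radius $\exp(-N^s)$, and $(\mathrm C_s)$ fails. We do not know the largest exponent $1/n$ can be raised to in \eqref{Dio}.

For a group that is not Diophantine, Theorem \ref{main-2} determines the critical exponent of the small value lemma, but it gives only a lower bound for that of the Schwarz lemma. The two may differ, as the example above shows. It would be interesting to compute the latter for $n\ge2$.

The suggestion made in \cite{Wa04} is more precise than Corollary \ref{cor-area}, in that it compares $\Theta_f(r)$ with $\omega_\tau(\Gamma_N)$ without a multiplicative constant. Our method gives the correct order of magnitude, but we do not know whether $c'$ can be brought arbitrarily close to $1$ by taking $r/N$ large.

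Finally, our argument depends on joining points by paths, so it does not apply as it stands to $p$-adic analytic functions. We leave the $p$-adic analogue of Theorem \ref{main-1} open.

\end{document}
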